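# Kirillov–Reshetikhin crystals and affine geometric crystals at every Dynkin node

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathfrak a$ be an affine Lie algebra with index set $I$, let $k\in I\setminus\{0\}$, and let $V^{k,s}$ $(s\ge1)$ be the Kirillov–Reshetikhin (KR) modules of $U_q'(\mathfrak a)$. Put $c_k=\max(1,2/(\alpha_k,\alpha_k))$. Two conjectures lie behind the paper of Misra and Nakashima [MN]. I state them as in that paper.

**Conjecture 1** (Hatayama et al. [HKO]). Every $V^{k,s}$ has a crystal base $B^{k,s}$, which is perfect if $c_k$ divides $s$.

**Conjecture 2** (Kashiwara–Nakashima–Okado [KNO]). For every affine $\mathfrak g$ and every $k\neq0$, there is a positive $\mathfrak g$-geometric crystal whose ultra-discretization is the limit of a coherent family of perfect crystals for the Langlands dual $\mathfrak g^L$.

**Previous results.** The following account is from memory.

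Crystal bases, or pseudobases (bases up to sign), were known for $s=1$ [Ka], for nonexceptional types [KMN2, OS], for $G_2^{(1)}$ and $D_4^{(3)}$ [Nao], and for certain nodes in the other types [BS, NS]. To my knowledge, existence was open for several nodes of $E_7^{(1)},E_8^{(1)},F_4^{(1)},E_6^{(2)}$. Perfectness was known for nonexceptional types [FOS] and in some exceptional cases.

Conjecture 2 was known for $k=1$ in nonexceptional types [KNO] and in types $G_2^{(1)},D_4^{(3)}$ (Nakashima; Igarashi–Misra–Nakashima). It was known for all nodes in type $A_n^{(1)}$ [MN, Fr], and in some low-rank cases such as the spin nodes of $D_5^{(1)}$ and $D_6^{(1)}$ (Igarashi, Misra, Pongprasert).

**New results.** Throughout, the affine type is arbitrary except for $A_1^{(1)}$ and $A_{2n}^{(2)}$.

**Theorem A.** Every KR module $V^{k,s}$ has a crystal base. Its crystal $B^{k,s}$ is simple.

**Theorem B.** Let $\mathfrak a=\mathfrak g^L$. For every $k\ne0$ there is a positive $\mathfrak g$-geometric crystal $X$, with positive functions $\chi_i$ $(i\in I)$, whose ultra-discretization $\mathcal X$ has the following properties.

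1. For every dominant classical weight $\Lambda=(\Lambda_i)$ of $\mathfrak a$ of level $l\ge1$, the set
$$\mathcal X(\Lambda)=\{\xi\in\mathcal X:\chi_i(\xi)\le\Lambda_i\text{ for all }i\},$$
with the shifted crystal structure (5.4), is isomorphic to $B^{k,lc_k}$.
2. $B^{k,lc_k}$ is perfect of level $l$.
3. The family $\{B^{k,lc_k}\}_{l\ge1}$ is coherent, with limit $\mathcal X$.

Conjecture 1 was already known in the excluded types, at least with pseudobases, so no case of it remains open in that form. Conjecture 2 now holds except possibly for $A_{2n}^{(2)}$ with $k\ge2$, which I do not treat. I also do not discuss the further compatibility and uniqueness clauses in the formulation of [KNO].

**Methods and credit.** Obtaining crystal bases from positive forms is the method of [KMN2]. I prove positivity by adapting the "ends of complementary series" argument for Speh representations, known from the work of Tadić [Ta]. The same complementary series then replaces the case-by-case norm estimates.

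The variety $X$ is an orbit in an affine Grassmannian, treated as a unipotent crystal in the sense of [BK]. It has one chart of the kind used in [KNO, MN] for each vertex of a weight polytope. All comparisons are reduced to the edges of that polytope.

## 2. Conventions

The affine Weyl group $W$ acts on classical level-zero weights through the finite Weyl group $W_0$. Translations act on level-zero affine weights by $t_\eta\beta=\beta-(\eta,\beta)\delta$. For a sequence $\mathbf i=(i_1,\dots,i_h)$ put
$$w_{\mathbf i}=s_{i_h}\cdots s_{i_1},\qquad \beta_m=s_{i_1}\cdots s_{i_{m-1}}\alpha_{i_m}.$$
If $\mathbf i$ is reduced, the $\beta_m$ are the inversions of $w_{\mathbf i}$, that is, the positive roots it makes negative. Otherwise two of the $\beta_m$ are opposite.

Write $w\le w'$ for inclusion of inversion sets. Equivalently, a reduced sequence for $w$ can be prolonged to one for $w'$. The inversions of $t_\eta$ satisfy $(\eta,\beta)>0$. Conversely, each positive root with $(\eta,\beta)>0$ is an inversion of $t_{M\eta}$ for $M\gg0$.

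Let $\lambda$ be a positive multiple of the level-zero fundamental weight $\varpi_k$, and let $\Pi_\lambda=\operatorname{conv}(W_0\lambda)$. We use two standard facts.

* **(P1)** The face on which $(\eta,\cdot)$ is maximal is the convex hull of one orbit of $\operatorname{Stab}_{W_0}(\eta)$. Every edge with a chosen endpoint is conjugate to $[\lambda,s_k\lambda]$, whose midpoint is dominant.
* **(P2)** If a root has strictly opposite signs at the ends of an edge, its reflection exchanges those ends.

In a seminormal crystal put $F_ib=\tilde f_i^{\varphi_i(b)}b$ and $F_{\mathbf i}=F_{i_h}\cdots F_{i_1}$. The *$\mathbf i$-data* of $b$ are the numbers
$$n_m=\varepsilon_{i_m}(F_{i_{m-1}}\cdots F_{i_1}b).$$
By induction on $h$,
$$\operatorname{wt}F_{\mathbf i}b=w_{\mathbf i}\Big(\operatorname{wt}b+\sum n_m\beta_m\Big).\tag{2.1}$$

**Lemma 2.1.** Let a seminormal crystal have all its weights in $\Pi_\lambda\cap(\lambda+\sum\mathbb Z\alpha_i)$. Suppose that $\lambda$ occurs and that weights on edges have multiplicity at most one. Let $\Sigma$ be the set of elements whose weights lie on edges. Then every lattice point on an edge occurs, $\varepsilon_i$ and $\varphi_i$ are determined on $\Sigma$ by the weight, and $F_i\Sigma\subset\Sigma$.

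*Proof.* The set of weights is $W$-invariant and contains the $k$-string through $\lambda$. This gives the first claim. The elements on an edge parallel to $\alpha_i$ form one $i$-string. If $b$ is on any other edge, then $\operatorname{wt}b\pm\alpha_i$ cannot both lie in $\Pi_\lambda$. So $b$ is an end of its $i$-string, and $\operatorname{wt}F_ib\in\{\operatorname{wt}b,s_i\operatorname{wt}b\}$. ∎

## 3. Proof of Theorem A

### 3.1. Quoted results

Let $\mathbf U=U'_q(\mathfrak a)$, where $q_i=q$ for short roots, with coproduct
$$\Delta e_i=e_i\otimes K_i^{-1}+1\otimes e_i,\qquad \Delta f_i=f_i\otimes1+K_i\otimes f_i.$$
Let $\Psi$ be the anti-involution with $\Psi(K_i)=K_i$ and $\Psi(e_i)=q_i^{-1}K_i^{-1}f_i$. A pairing is *admissible* if $(Pv,v')=(v,\Psi(P)v')$ for all $P\in\mathbf U$. Tensor products of admissible pairings are admissible.

Let $M_x$ be the twist of a module $M$ by $e_0\mapsto xe_0$, $f_0\mapsto x^{-1}f_0$. An admissible form on $M$ pairs $M_x$ admissibly with $M_{1/x}$.

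Order $\mathbb Q(q)$ by making $q$ a positive infinitesimal. Let $\mathbb K$ be its real closure, $\mathbb O\subset\mathbb K$ the valuation ring of elements bounded by an integer, and $\mathfrak m$ its maximal ideal. Put
$$R=\{f/g:\ f\in\mathbb Z[q^{\pm1}],\ g\in1+q\mathbb Z[q]\}.$$
Let $\kappa=q_k$ in untwisted types and $\kappa=q$ in twisted types. Write $V^s=V^{k,s}$ and $V=V^1$, and let $V^0$ be the trivial module.

**(K1)** [Ka, N2, BN] The module $V$ has a positive definite admissible form and a global basis. In particular, it has extremal vectors $u_\mu$ $(\mu\in W_0\varpi_k)$ such that
$$f_i^{(n)}u_\mu=u_{s_i\mu}\quad\text{whenever } i\in I\text{ and } n=\langle\mu,\alpha_i^\vee\rangle\ge0.\tag{3.1}$$

**(K2)** (Fusion; [KMN2, OS, NS].) The module $V^s$ is the submodule generated by $u=u_{\varpi_k}^{\otimes s}$ in the suitably ordered tensor product of $V_{\kappa^{1-s}},V_{\kappa^{3-s}},\dots,V_{\kappa^{s-1}}$. It is absolutely simple. It has a nondegenerate symmetric admissible form with $(u,u)=1$. This form is $R$-valued on the $R$-span $V^s_R$ of the vectors obtained from $u$ by divided powers.

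The weights of $V^s$ lie in $\Pi=\Pi_{s\varpi_k}$. Those on edges have multiplicity one, because the standard edge carries the $(s+1)$-dimensional KR module of the quantum loop $\mathfrak{sl}_2$ at node $k$.

**(K3)** ([N1, H1, H2]; see also [KKOP].) The module $V^{s+1}\otimes V^{s-1}$ is simple. It is the composition factor of $V^s_\kappa\otimes V^s_{1/\kappa}$ containing the top weight.

Moreover, let $m$ be the highest monomial in the $q$-character of a KR module, with rightmost factor $Y_{k,b}$. Then every other monomial is $mA_{k,b\kappa}^{-1}$ times a product of monomials $A_{i,a}^{-1}$.

### 3.2. Positivity

Extend scalars to $\mathbb K$ and put $M(x)=V^s_x\otimes V^s_{1/x}$.

**Lemma 3.1.** If $\kappa<x<\kappa^{-1}$, then $M(x)$ is absolutely simple.

*Proof.* Reducibility requires $x^2$ to be a root of unity times an integral power of $q$, and hence $x^2\in q^{\mathbb Z}$. In that case the two strings of spectral parameters are shifted relative to one another by strictly less than one step $\kappa^2$.

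The rightmost factor of $A^{-1}_{k,b\kappa}$ is $Y^{-1}_{k,b\kappa^2}$. It therefore lies strictly to the right of both strings, whichever string ends at $b$. By (K3), every monomial of the product except the highest is right-negative in the sense of [FM], and so is not dominant. A module with only one dominant monomial is simple. ∎

**Proposition 3.2.** The form on $V^s$ is positive definite. For $\kappa<x<\kappa^{-1}$, the module $M(x)$ has a positive definite admissible form.

*Proof.* The first statement holds for $s=1$ by (K1). Assume it for $s$.

For $x$ in the interval, $M(x)$ is simple. Its $\Psi$-dual is $M(1/x)$, which is isomorphic to $M(x)$ because it has the same $q$-character. So $M(x)$ has a unique admissible form $(\,,)_x$ for which $\mathbf u=u\otimes u$ has norm one. This form is symmetric and nondegenerate.

The form is the unique solution of a linear system over $\mathbb K[x^{\pm1}]$, so it is rational in $x$ with no poles on the interval. Since $\mathbb K$ is real closed, its signature is constant there. At $x=1$ it is the tensor square of a positive definite form. This proves the second statement for $s$.

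For $P\in\mathbf U$, let $\omega_x(P)$ be the coefficient of $\mathbf u$ in $P\mathbf u\in M(x)$. It is a Laurent polynomial in $x$. On the open interval,
$$\omega_x(\Psi(P)P)=(P\mathbf u,P\mathbf u)_x\ge0.$$
Hence $\omega_\kappa(\Psi(P)P)\ge0$ as well.

The top weight has multiplicity one, so $\omega_\kappa$ can be computed in the composition factor $V^{s+1}\otimes V^{s-1}$. That module is generated by its top vector. Its tensor product form is therefore positive semidefinite. Restricting to $V^{s+1}\otimes u$ and using nondegeneracy proves the first statement for $s+1$. ∎

### 3.3. Braid operators at $q=0$

Let $M$ be a finite-dimensional module with a positive definite admissible form. Then
$$\mathbb L=\{v:(v,v)\in\mathbb O\}$$
is the $\mathbb O$-span of any orthonormal basis. The quotient $H=\mathbb L/\mathfrak m\mathbb L$ has dimension $\dim M$ and carries a positive definite form.

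Write a weight vector as $\sum_af_i^{(a)}v_a$ with $e_iv_a=0$. The summands are orthogonal. The squared norm of each nonzero summand lies in $(1+q\mathbb Z[q])(v_a,v_a)$. Hence the Kashiwara operators preserve $\mathbb L$ and induce mutually adjoint partial isometries of $H$, as in [KMN2].

Use Lusztig's operators in the normalization
$$T_i(f_i^{(a)}v)=(-1)^aq_i^{a(b+1)}f_i^{(b)}v\qquad(e_iv=0,\ \langle\operatorname{wt}v,\alpha_i^\vee\rangle=a+b).$$
They preserve $\mathbb L$. On $H$, the operator $T_i$ sends the top of each $i$-string to its bottom and kills the rest of the string. By [Lu, 5.2.2, 5.3.4], translated to our coproduct,
$$T_i(v\otimes v')=T_iv\otimes T_iv'\quad\text{if }e_iv'=0.\tag{3.2}$$

For a translation $t_\eta\in W$ with reduced sequence $\mathbf i$, put $T_\eta=T_{i_h}\cdots T_{i_1}$. This operator preserves classical weights. Twisting by $x$ multiplies $T_0$ on weight $\nu$ by $x^{-\langle\nu,\alpha_0^\vee\rangle}$. It therefore multiplies $T_\eta$ by $x^{-(\eta,\nu)}$.

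From now on, $\mathbb L$ and $H$ refer to $V^s$.

**Proposition 3.3.** The operator $T_\eta$ is nilpotent on $H_\nu$ unless $\nu$ maximizes $(\eta,\cdot)$ on $\Pi$.

*Proof.* Let $\mu$ be a maximizing vertex, and let $v_\mu\in V^s$ be an extremal vector of that weight. Every inversion $\beta$ of $t_\eta$ has $(\mu,\beta)\ge0$. So each factor $T_i$ of $T_\eta$, applied in turn to $v_\mu$, acts on a vector killed by $e_i$ and preserves its norm. In particular, $T_\eta v_\mu=\pm v_\mu$.

By (3.2), the subspace $V^s_\nu\otimes v_\mu$ of $M(x)$ is $T_\eta$-stable. The operator acts on it as
$$\pm x^{(\eta,\mu-\nu)}\,T_\eta|_{V^s_\nu}.$$

Take $x=\kappa^{-1/2}$. By Proposition 3.2, $T_\eta$ preserves an $\mathbb O$-lattice in $M(x)$. Hence the displayed operator has characteristic polynomial over $\mathbb O$. If $(\eta,\mu-\nu)>0$, every nonleading coefficient of the characteristic polynomial of $T_\eta|_{V^s_\nu}$ must therefore lie in $\mathfrak m$. ∎

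### 3.4. The pseudobase

Let $H_{\mathbb Z}$ be the image of $V^s_R\cap\mathbb L$ in $H$. The form is integer-valued on it. Nonzero quantum integers are units of $R$, so $H_{\mathbb Z}$ is stable under the weight projections, the string projections and the Kashiwara operators.

Let $\hat B$ be the set of norm-one vectors of $H_{\mathbb Z}$. Two such vectors are either orthogonal or equal up to sign. Each has only one nonzero weight component, and only one nonzero string component for each $i$. Hence $\hat B\cup\{0\}$ is stable under the Kashiwara operators.

**Proposition 3.4.** The set $\hat B$ spans $H$.

*Proof.* Its orthogonal complement $H'$ is graded and stable under the Kashiwara operators. Suppose $H'\neq0$, and let $\nu$ be a weight of $H'$ of maximal length.

Let $\nu'\in W_0\nu$ satisfy $\langle\nu',\alpha_i^\vee\rangle\ge0$. Then $\nu'+\alpha_i$ is longer than $\nu$, so $\tilde e_iH'_{\nu'}=0$. Thus $T_i$ maps $H'_{\nu'}$ injectively into $H'_{s_i\nu'}$.

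Choose a regular $\eta$ whose closed chamber contains $\nu$. Then $T_\eta$ maps $H'_\nu$ injectively to itself. By Proposition 3.3, $\nu$ is a vertex of $\Pi$. But the weight space at a vertex is spanned by an element of $\hat B$, a contradiction. ∎

Let $L$ be the intersection of $\mathbb L$ with the original $\mathbb Q(q)$-module. Lifts to $V^s_R$ of an orthonormal basis chosen from $\hat B$ form a basis of $L$ over $\mathbb O\cap\mathbb Q(q)$. So $(L,\hat B)$ is a crystal pseudobase. Put $B=\hat B/\{\pm1\}$.

For $J\subsetneq I$, the $J$-components of both $\hat B$ and $B$ are highest weight crystals, by the uniqueness of crystal bases in finite type [KMN2].

If $b\in\hat B$ is extremal, choose a regular $\eta$ whose closed chamber contains $\operatorname{wt}b$. No power of $T_\eta$ kills $b$, so $\operatorname{wt}b$ is a vertex. Thus $B$ is simple in the sense of [AK]. In particular, $B$ and $B\otimes B$ are connected.

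### 3.5. Reduction to edges, and the signs

The $F_i$ satisfy the braid relations on $B$ and on $\hat B$, since both sides of a relation send an element to the lowest element of its rank-two component. So $F_w$ is defined for $w\in W$. With $\Sigma\subset B$ as in Lemma 2.1, set
$$\Omega(b)=\{w\in W:F_wb\in\Sigma\}.$$

**Lemma 3.5.** Every $w\in W$ lies below an element of $\Omega(b)$. The set $\Omega(b)$ is connected under the adjacency $w\sim s_iw$.

*Proof.* By Lemma 2.1, $\Omega(b)$ is an upper set for $\le$.

By (2.1), the numbers $(\eta,\operatorname{wt}F_{t_\eta}^Mb)$ are nondecreasing in $M$. They are eventually constant, and from then on all the data $n_m$ vanish. So for large $M$, no power of $T_\eta$ kills a lift of $F_{t_{M\eta}}b$. By Proposition 3.3, its weight maximizes $(\eta,\cdot)$. By (P1), it follows that
$$t_{M\eta}\in\Omega(b)\text{ for }M\gg0,\quad\text{if $\eta$ lies on at most one root hyperplane.}$$

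If $\eta'$ lies in the closed chamber of a regular $\eta$, then $t_{\eta'}\le t_{M\eta}$ for $M\gg0$. Passing through generic points of the walls, we see that all these large translations lie in one component of $\Omega(b)$.

Finally, the inversions of any $w$ are positive on a generic vector pointing from the alcove of $w^{-1}$ to the fundamental alcove. Hence $w\le t_{M\eta}$ for some regular $\eta$ and all large $M$. Both claims follow. ∎

A vector of $V^s$ with weight on an edge $[s\mu,s\mu']$ is a combination of pure tensors in $u_\mu$ and $u_{\mu'}$. Call it *positive* if it is nonzero and all its coefficients are nonnegative.

If $v$ is positive, so is the last nonzero vector $f_i^nv$. This is clear if the edge is parallel to $\alpha_i$. Otherwise it follows from (P2) and (3.1). Starting from the vectors $f_k^mu$, we obtain a positive vector in every edge weight space. So each element of $\Sigma$ has a distinguished positive lift to $\hat B$, and the $F_i$ preserve these lifts.

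Let $B^+$ consist of the $\hat b\in\hat B$ such that $F_w\hat b$ is positive for $w\in\Omega(b)$. By Lemma 3.5, this condition does not depend on $w$. Hence $\hat B=B^+\sqcup-B^+$.

Choosing $w\ge s_i$ shows that $\hat b\in B^+$ if and only if $F_i\hat b\in B^+$. Thus $B^+$ is a union of $i$-strings for every $i$, and $(L,B^+)$ is a crystal base. This proves Theorem A. ∎

## 4. The geometric crystal

From now on, $\alpha_i$, $\beta_m$ and $\delta$ are roots of $\mathfrak g$. The simple roots of $\mathfrak a=\mathfrak g^L$ are the $\alpha_i^\vee$. A classical weight of $\mathfrak a$ is an integral linear form $\Lambda$ on $\bigoplus\mathbb Z\alpha_i$. Its coordinates are $\Lambda_i=\langle\Lambda,\alpha_i\rangle$ and its level is $\langle\Lambda,\delta\rangle$.

### 4.1. The variety

Realize $\mathfrak g$ using an adjoint simple group $\dot G$ with a pinned automorphism $\sigma$ of order $r\in\{1,2,3\}$. Let $\dot T$ and $\dot U^\pm$ be its maximal torus and maximal unipotent subgroups, and let $\zeta=e^{2\pi\sqrt{-1}/r}$. Put
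$$\mathcal G=\{g\in\dot G(\mathbb C[z^{\pm1}]):\sigma(g(z))=g(\zeta z)\}.$$

This group contains the root subgroups $x_i(a),y_i(a)$ for $i\in I$. It also contains $T=\dot T^\sigma$, whose cocharacters are the level-zero weights of $\mathfrak a$. Let $\mathcal N\subset\mathcal G$ consist of the loops with values in the normalizer of $\dot T$. Then $\mathcal N/T$ is the extended affine Weyl group.

Let $\bar s_i\in\mathcal N$ be the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then
$$x_i(a)=y_i(1/a)\,\alpha_i^\vee(a)\bar s_i\,y_i(1/a),\qquad y_i(a)=x_i(1/a)\,\alpha_i^\vee(1/a)\bar s_i^{-1}x_i(1/a),\tag{4.1}$$
$$x_i(a)y_i(b)=y_i(b/D)\,x_i(aD)\,\alpha_i^\vee(D),\qquad D=1+ab.\tag{4.2}$$

Apply (K1) to $\mathfrak g$, specialize at $q=1$, and take the composition factor $\bar V$ containing the extremal vectors. Finite-dimensional simple modules of loop algebras are tensor products of evaluation modules (see [CFS]). So $\bar V$ is a fundamental representation of $\operatorname{Lie}\dot G$, for a node $\dot k$ over $k$, evaluated at some $z_0\in\mathbb C^*$. We fix this $z_0$, which will make all signs consistent.

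Let $\dot\lambda$ be the fundamental coweight at $\dot k$. Then
$$\lambda:=\sum_{j=0}^{r-1}\sigma^j\dot\lambda$$
is the weight $c_k\varpi_k$ of $\mathfrak a$. From now on $\Pi=\Pi_\lambda$.

For a vertex $\mu=w\lambda$, put $\dot\mu=w\dot\lambda$. Let $p_\mu$ be the class of $\dot\mu(z-z_0)^{-1}$ in the affine Grassmannian $\dot G((z-z_0))/\dot G[[z-z_0]]$. Define
$$X=\dot G[[z-z_0]]\cdot p_\lambda.$$
This is an irreducible $\mathcal G$-variety of dimension
$$N=\sum_{\dot\alpha>0}\langle\dot\lambda,\dot\alpha\rangle=\ell(t_\lambda).$$
Its standard projection to a partial flag variety gives an equivariant map $X\to\mathbb P(\bar V)$. We index the extremal vectors of $\bar V$ by the vertices of $\Pi$, so that $p_\mu\mapsto[u_\mu]$.

To each vertex or edge $\Gamma$ of $\Pi$, with centre $\eta_\Gamma$, we attach a torus $C_\Gamma\subset X$.

* For a vertex, $C_\mu=\{p_\mu\}$.
* For an edge $E=[\mu,\mu']$, we have $\dot\mu'=\dot\mu-\dot\alpha^\vee$ for a root with $\langle\dot\mu,\dot\alpha\rangle=1$. The corresponding $SL_2$ sweeps out a projective line through $p_\mu$ and $p_{\mu'}$. Let $C_E$ be this line with those two points removed. Its coordinate $c$ is defined by the image $[u_\mu+cu_{\mu'}]$ in $\mathbb P(\bar V)$.

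The group $\mathcal N$ permutes these tori as it permutes the faces, and $T$ rescales $c$ by a character. We need the following fact.

**(C)** If $\langle\eta_\Gamma,\alpha_i\rangle>0$, then $x_i(a)$ fixes $C_\Gamma$ pointwise, and $\bar s_i^{-1}:C_\Gamma\to C_{s_i\Gamma}$ preserves the coordinate.

The second assertion follows from (P2) and (3.1). For the first, conjugate $\Gamma$ to $\lambda$ or $[\lambda,s_k\lambda]$. The root subgroup then lies in $\dot U^+[[z-z_0]]$, which fixes $p_\lambda$. In the edge case it consists of loops in the unipotent radical of the minimal parabolic at $\dot k$. The relevant $SL_2$ normalizes that radical, so the whole line is fixed.

### 4.2. All charts are positively equivalent

A word in the letters $x_i,y_i$, followed by $C_\Gamma$, denotes the map from a torus to $X$ obtained by giving each letter its own parameter. Write $\sim$ if two such maps differ by a birational map of tori that is positive in both directions. There are four elementary equivalences.

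1. Braid moves among the $y_i$ are equivalences [BZ].
2. Adjacent letters $x_i,y_j$ may be interchanged. They commute if $i\ne j$. If $i=j$, use (4.2) and move the torus factor to the right. The inverse map is positive because $ab$ is unchanged.
3. If $\langle\eta_\Gamma,\alpha_i\rangle>0$, then $y_iC_\Gamma\sim x_iC_{s_i\Gamma}$. This follows from (4.1) and (C).
4. If $E=[\mu,s_i\mu]$ is an edge and $\langle\mu,\alpha_i\rangle>0$, then $y_iC_\mu\sim C_E$. Indeed, $y_i(a)u_\mu=u_\mu+au_{s_i\mu}$.

Say that $\mathbf i$ *descends from* $\Gamma$ if $\langle\eta_\Gamma,\beta_m\rangle>0$ for all $m$. Such a sequence is reduced. Repeated use of moves 2 and 3 gives
$$y_{i_h}\cdots y_{i_1}C_\Gamma\sim x_{i_1}\cdots x_{i_h}C_{w_{\mathbf i}\Gamma}.\tag{4.3}$$

For a vertex $\mu$, write $t_\mu=\tau w_{\mathbf i}$, with $\mathbf i$ reduced of length $N$ and $\tau$ of length zero. The diagram automorphism $\tau$ does not depend on $\mu$. The *$x$-chart* and *$y$-chart* of $(\mu,\mathbf i)$ are
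$$x_{i_1}(a_1)\cdots x_{i_N}(a_N)\,p_{\tau^{-1}\mu},\qquad y_{i_N}(b_N)\cdots y_{i_1}(b_1)\,p_\mu.$$
Each $\alpha_i$ takes both signs on the vertices. So each $i$ is the leftmost index of some $x$-chart and of some $y$-chart.

**Proposition 4.1.** All these charts are equivalent.

*Proof.* By (4.3) and move 1, it suffices to compare the $y$-charts at the two ends of an edge $E=[\mu,\mu']$.

Consider the real roots that are positive on $\mu$ and whose reflections exchange $\mu$ and $\mu'$. They form a progression with step $c_k\delta$, and they take the value $c_k$ on $\mu$. So exactly one of them, say $\beta=\beta_p$, is an inversion of $t_\mu$. The corresponding inversion of $t_{\mu'}$ is $\beta'=c_k\delta-\beta$. Since $s_{\beta'}s_\beta=t_{\mu-\mu'}$,
$$t_\mu s_\beta=t_{\mu'}s_{\beta'}.\tag{4.4}$$

By (P2), $\langle\eta_E,\beta_m\rangle>0$ for $m\ne p$. Deleting $i_p$ from $\mathbf i$ replaces $\beta_m$ by $s_\beta\beta_m$ for $m>p$, and $s_\beta$ fixes $\eta_E$. So the shortened sequence descends from $E$. It is therefore a reduced sequence for $\tau^{-1}t_\mu s_\beta$.

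Put $v=s_{i_{p-1}}\cdots s_{i_1}$. By (4.3) and moves 2 and 4,
$$\begin{aligned}
y_{i_p}y_{i_{p-1}}\cdots y_{i_1}C_\mu
&\sim x_{i_1}\cdots x_{i_{p-1}}\,y_{i_p}C_{v\mu}\\
&\sim x_{i_1}\cdots x_{i_{p-1}}C_{vE}\\
&\sim y_{i_{p-1}}\cdots y_{i_1}C_E.
\end{aligned}$$
Thus the $y$-chart at $\mu$ is equivalent to a reduced $y$-word for $\tau^{-1}t_\mu s_\beta$ applied to $C_E$. The same holds for $\mu'$. Now use (4.4) and move 1. ∎

### 4.3. The structure functions

Let $\mathcal R$ be the group of $\sigma$-equivariant rational loops that are regular outside $0$, $\infty$ and the points $\zeta^jz_0$. Then $\mathcal R/\mathcal G$ embeds in the affine Grassmannian.

Let $\mathcal U^+\subset\mathcal R$ consist of the loops regular at $0$ with value in $\dot U^+$. Let $\mathcal U^-$ consist of those regular at $\infty$ with value in $\dot U^-$. Put $U^\pm=\mathcal U^\pm\cap\mathcal G$. The simple root coordinates are additive characters $\chi_i$ of $\mathcal U^+$ and $\varepsilon_i$ of $\mathcal U^-$, with
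$$\chi_i(x_j(a))=\varepsilon_i(y_j(a))=\delta_{ij}a.$$

We use two standard facts [Ku].

* The double cosets $U^-\mathsf nU^+$, for $\mathsf n\in\mathcal N$, are distinct.
* With $U_w^-=U^-\cap wU^+w^{-1}$, there is a unique factorization $\mathcal U^-=(\mathcal U^-\cap w\,\mathcal U^-w^{-1})\,U_w^-$. The second factor depends polynomially on a finite jet at $\infty$.

A *presentation* of $\xi\in X$ is a triple $(g_-,\mathsf n,g_+)\in\mathcal U^-\times\mathcal N\times\mathcal U^+$ such that $g_+=g_-\mathsf n$ represents $\xi$. The element $\mathsf n$ is determined by $\xi$. Call its Weyl group image $v$ the *position* of $\xi$. The element $g_-$ is determined up to right multiplication by $U_v^-$.

The point $p_\mu$ has position $t_\mu$. A presentation is given by
$$g_\pm=\prod_{j=0}^{r-1}(\sigma^j\dot\mu)\big(1-(\zeta^{-j}z/z_0)^{\pm1}\big)^{-1}.\tag{4.5}$$

Fix a lift $\bar\tau\in\mathcal N$ of $\tau$. A point of position $\tau$ has a unique presentation. For such a point, define
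$$\varepsilon_i(\xi)=\varepsilon_i(g_-),\qquad\chi_i(\xi)=\chi_i(g_+),\qquad\gamma(\xi)=\mathsf n\bar\tau^{-1}\in T.$$
Put $\gamma_i=\alpha_i(\gamma)$ and $\varphi_i=\varepsilon_i\gamma_i$.

**Proposition 4.2.** The charts are birational, and their points have position $\tau$. In the $x$-chart and the $y$-chart respectively,
$$\gamma=\mathrm{const}\cdot\prod\beta_m^\vee(a_m),\qquad\varepsilon_{i_1}=1/a_1,\qquad\chi_j=\sum_{i_m=j}a_m+\cdots,\tag{4.6}$$
$$\gamma=\mathrm{const}\cdot\prod\beta_m^\vee(b_m)^{-1},\qquad\chi_{i_N}=1/b_N,\qquad\varepsilon_j=\sum_{i_m=j}b_m+\cdots.\tag{4.7}$$
The dots denote Laurent polynomials all of whose monomials have negative total degree.

*Proof.* Let $\xi$ have a presentation $(g_-,\mathsf n,g_+)$ and position $wv'$, where $w=w_{\mathbf i}$ is reduced and lengths add. By (4.1),
$$x_{\mathbf i}(a):=x_{i_1}(a_1)\cdots x_{i_h}(a_h)=v_1\mathsf m v_2,\qquad\mathsf m=\alpha_{i_1}^\vee(a_1)\bar s_{i_1}\cdots\alpha_{i_h}^\vee(a_h)\bar s_{i_h}.$$
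Here $v_1\in U^-$ and $v_2\in U_w^-$ are unique and depend regularly on $a\in(\mathbb C^*)^h$.

Factor $v_2g_-=g'v_3$, with $g'\in\mathcal U^-\cap w\,\mathcal U^-w^{-1}$ and $v_3\in U_w^-$. Since lengths add, $\mathsf n^{-1}v_3\mathsf n\in U^+$. So $x_{\mathbf i}(a)\xi$ has position $v'$ and presentation
$$\big(v_1\mathsf m g'\mathsf m^{-1},\ \ \mathsf m\mathsf n,\ \ x_{\mathbf i}(a)\,g_+\,\mathsf n^{-1}v_3^{-1}\mathsf n\big).\tag{4.8}$$

For a single letter $i$, the first entry of (4.8) has $\varepsilon_i=1/a$. This value is independent of the presentation, because $s_iv'$ is longer than $v'$ and so $\varepsilon_i$ vanishes on $U^-_{v'}$.

Now start from $p_{\tau^{-1}\mu}$, whose position is $w_{\mathbf i}\tau$. A point of the $x$-chart then determines $a_1,a_2,\dots$ successively. So the chart is injective, and it is birational because $\dim X=N$. Formula (4.8) also gives the position and the first two formulas of (4.6).

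For the third formula, replace $a$ by $\rho a$ and let $\rho\to\infty$. The principal grading shows that $v_2\to1$. The element $g_-$ in (4.5) is $\dot T$-valued, so it lies in $w\,\mathcal U^-w^{-1}$. Hence $v_3\to1$. By (4.8), the Laurent polynomial $\chi_j-\sum_{i_m=j}a_m$ tends to zero. Its monomials therefore have negative degree.

For (4.7), interchange $+$ and $-$, using $g_-=g_+\mathsf n^{-1}$ and the second identity in (4.1). If $\mathsf n_\mu$ is the middle entry for $p_\mu$, the middle entry in the $y$-chart is
$$\mathsf n_\mu\,\bar s_{i_1}\alpha_{i_1}^\vee(b_1)\cdots\bar s_{i_N}\alpha_{i_N}^\vee(b_N).$$
Since $\mathsf n_\mu$ centralizes $T$, this gives the formula for $\gamma$. ∎

Choose $\bar\tau$ so that the constant is $1$ in one chart. Define
$$e_i^c(\xi)=x_i\Big(\frac{c-1}{\varepsilon_i(\xi)}\Big)\,\xi.$$

**Proposition 4.3.** These data make $X$ a geometric crystal, and the charts define a positive structure on it. The functions $\chi_j$ and the actions $(a,\xi)\mapsto x_i(a)\xi,\ y_i(a)\xi$ are positive. In an $x$-chart with $i_1=i$,
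$$\chi_j=\frac{\delta_{j,i}}{\varepsilon_i}+\psi_j+\frac{\rho_i\,\delta_{j,\tau^{-1}i}}{\varphi_i},\tag{4.9}$$
where $\psi_j$ is independent of $a_1$ and $\rho_i$ is a nonzero constant.

*Proof.* The subgroup $\ker\varepsilon_i\subset\mathcal U^-$ is normalized by $x_i(a)$. Put $D=1+a\varepsilon_i(\xi)$. By (4.2),
$$x_i(a)g_-=g_-'\,\alpha_i^\vee(D)\,x_i(a/D),\qquad g'_-\in\mathcal U^-,\quad\varepsilon_i(g_-')=\varepsilon_i(\xi)/D.$$
So $x_i(a)\xi$ has the presentation
$$\big(g_-',\ \ \alpha_i^\vee(D)\mathsf n,\ \ x_i(a)\,g_+\,\mathsf n^{-1}x_i(-a/D)\mathsf n\big).\tag{4.10}$$
Thus $e_i^c$ multiplies $\gamma$ by $\alpha_i^\vee(c)$ and divides $\varepsilon_i$ by $c$.

For $|J|=2$, project $g_-\gamma$ to the negative Borel subgroup of the reductive Levi subgroup of type $J$. By (4.10), this map is equivariant for the positive unipotent subgroup of that Levi. It therefore makes $X$ a unipotent crystal for the Levi. By [BK, Theorem 3.8], the operators defined from a unipotent crystal by our formula for $e_i^c$ form a geometric crystal. This gives all the axioms involving two indices.

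In an $x$-chart starting with $i$, the map $e_i^c$ is $a_1\mapsto ca_1$, and $x_i(a)$ is $a_1\mapsto a_1+a$. Similarly, $y_i(a)$ adds $a$ to $b_N$ in a suitable $y$-chart. All positivity statements now follow from Propositions 4.1 and 4.2.

Finally, write $\bar\tau^{-1}x_i(a)\bar\tau=x_{\tau^{-1}i}(\rho_ia)$. Then (4.10) gives
$$\chi_j(e_i^c\xi)-\chi_j(\xi)=\delta_{j,i}\frac{c-1}{\varepsilon_i}+\rho_i\,\delta_{j,\tau^{-1}i}\frac{c^{-1}-1}{\varphi_i},$$
which is (4.9). ∎

## 5. Proof of Theorem B

Let $\mathcal X$ be the max-plus ultra-discretization of $X$. It is a crystal for $\mathfrak a$. Each chart identifies it with $\mathbb Z^N$, and the origin $0$ is common to all charts. We keep the letters $\varepsilon_i,\varphi_i,\chi_i$ for the ultra-discretized functions, and write $\operatorname{wt}$ for that of $\gamma$.

### 5.1. Weight estimates

Let $A_m$ and $A_m'$ be the coordinates of $\xi\in\mathcal X$ in the $x$-chart and the $y$-chart of $(\mu,\mathbf i)$.

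Ultra-discretization computes weighted degrees. So if a positive function is a Laurent polynomial, its ultra-discretization is the maximum over its monomials, whatever the signs of their coefficients. By (4.6) and (4.7),
$$A_m\le\chi_{i_m}(\xi),\qquad A'_m\le\varepsilon_{i_m}(\xi).\tag{5.1}$$

For any weight $\Lambda$ of level $l$,
$$\sum\Lambda_{i_m}\beta_m^\vee=\Lambda-w_{\mathbf i}^{-1}\Lambda=\Lambda-\tau\Lambda+l\mu.$$
The formulas for $\gamma$ therefore give
$$\tau\Lambda-\Lambda+\operatorname{wt}\xi=l\mu-\sum(\Lambda_{i_m}-A_m)\beta_m^\vee,\tag{5.2}$$
$$\tau\Lambda-\Lambda-\operatorname{wt}\xi=l\mu-\sum(\Lambda_{i_m}-A'_m)\beta_m^\vee.\tag{5.3}$$
Since $\langle\mu,\beta_m\rangle>0$, we also have:

**(∗)** If a linear form $\eta$ is maximal on $\Pi$ at $\mu$, then $\eta(\beta_m^\vee)\ge0$. Equality holds only if $s_{\beta_m}\mu$ is also a maximizer.

**Lemma 5.1.** The weight $\varepsilon(\xi)=(\varepsilon_i(\xi))_i$ has nonnegative level. It is zero only for $\xi=0$.

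*Proof.* Take $\Lambda=\varepsilon(\xi)$, and let $\nu$ be the left side of (5.3). By (5.1) and (∗), $\eta(\nu)\le l\max_\Pi\eta$ for every $\eta$. Adding the inequalities for $\eta$ and $-\eta$ gives $l\ge0$.

If $\Lambda=0$, these inequalities force $\nu=0$. Applying a generic $\eta$ to (5.3), at the vertex maximizing it, then gives $A'_m=0$ for all $m$. ∎

### 5.2. The crystal $\mathcal X(\Lambda)$

Fix a dominant $\Lambda$ of level $l\ge1$. Then $0\in\mathcal X(\Lambda)$. Put
$$\varepsilon_i^\Lambda=\varepsilon_i+\Lambda_i,\qquad\varphi_i^\Lambda=\varphi_i+\Lambda_{\tau^{-1}i},\qquad\operatorname{wt}^\Lambda=\operatorname{wt}+\tau\Lambda-\Lambda.\tag{5.4}$$
A Kashiwara operator that leaves $\mathcal X(\Lambda)$ is declared to vanish.

The three terms of (4.9) have degrees $1,0,-1$ in $a_1$, so they cannot cancel. Hence $\mathcal X(\Lambda)$ meets each infinite $i$-string of $\mathcal X$ either not at all or in exactly the interval where $\varepsilon_i^\Lambda,\varphi_i^\Lambda\ge0$. Thus $\mathcal X(\Lambda)$ is seminormal.

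By (5.1), the shifted coordinates $n_m=\Lambda_{i_m}-A_m$ are nonnegative on $\mathcal X(\Lambda)$. By (5.2) and (∗), all its weights lie in $l\Pi$.

Suppose the weight of $\xi$ lies on an edge at $l\mu$. Apply to (5.2) a linear form exposing that edge. Every $n_m$ must vanish, except the one belonging to the inversion $\beta_p$ found in Proposition 4.1. That coordinate is determined by the weight. So weights on edges have multiplicity at most one.

**Lemma 5.2.** The crystal $\mathcal X(\Lambda)$ is connected and has an element of weight $l\lambda$.

*Proof.* Put $i=i_1$, $j=\tau^{-1}i$ and $\nu=\tau^{-1}\mu$. The pair $(s_i\mu,(i_2,\dots,i_N,j))$ defines another $x$-chart. We claim that if $\xi$ has shifted coordinates $(n_1,\dots,n_N)$, then $F_i\xi$ has shifted coordinates $(n_2,\dots,n_N,0)$ in the new chart.

Apply the ultra-discretization of $y_j(b)$, with $b$ of degree $-\Lambda_j$. It fixes $\xi$. Indeed, in a $y$-chart starting with $j$, the leftmost coordinate of $\xi$ is $-\chi_j(\xi)\ge-\Lambda_j$.

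Now compute the same action in the $x$-chart, by moving $y_j(b)$ to the right using (4.2). Every factor $D$ has degree zero, because $A_m\le\Lambda_j$ whenever $i_m=j$. So no parameter changes its degree. At the right end, use
$$y_j(b)p_\nu=x_j(1/b)p_{s_j\nu}.$$
This shows that $\xi$ is obtained by the ultra-discretized action of $x_i$ from the point $\xi'$ with new shifted coordinates $(n_2,\dots,n_N,0)$. In particular, $\xi$ and $\xi'$ lie on the same $i$-string of $\mathcal X$.

By (5.2),
$$\operatorname{wt}^\Lambda\xi'=s_i(\operatorname{wt}^\Lambda\xi+n_1\alpha_i^\vee).$$
Also $n_1=\varepsilon_i^\Lambda(\xi)$. Comparing with (2.1) gives $\xi'=F_i\xi$, which proves the claim.

After $N$ such steps, every element has been sent to one and the same element, whose shifted coordinates are all zero. Its weight is a vertex of $l\Pi$. By Weyl symmetry, $l\lambda$ also occurs. ∎

### 5.3. Identification with the KR crystal

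Let $R_i(n)$ be the ultra-discretized action of $x_i(a)$, with $a$ of degree $\Lambda_i-n$. It moves a point along its $i$-string, replacing $\varepsilon_i^\Lambda$ by $\min(\varepsilon_i^\Lambda,n)$. For $n\ge0$ it preserves $\mathcal X(\Lambda)$.

We need two finite-type results, and only in rank two.

* For an element of a highest weight crystal and a reduced sequence $\mathbf i$ for the longest element, the $\mathbf i$-data of §2 are its Lusztig parameters [MG].
* Lusztig parameters for two reduced sequences are related by the min-plus tropicalization of the identity $x_{\mathbf i}(a)=x_{\mathbf i'}(a')$ in the Langlands dual group [BZ, Theorem 5.2].

That identity is unchanged when all parameters of one colour are rescaled together, so the shifts by $\Lambda_i$ do not affect it. We obtain the following statement for $B=B^{k,lc_k}$.

**(L)** For $b\in B$ with $\mathbf i$-data $(n_m)$, the operator $R_{i_1}(n_1)\cdots R_{i_h}(n_h)$ is unchanged by braid moves in $\mathbf i$.

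Both $B$ and $\mathcal X(\Lambda)$ satisfy the hypotheses of Lemma 2.1 for the polytope $l\Pi$. Matching weights therefore defines a map $\theta_0:\Sigma\to\mathcal X(\Lambda)$ on the edge elements of $B$, and
$$\theta_0(b)=R_i(\varepsilon_i(b))\,\theta_0(F_ib)\qquad(b\in\Sigma).\tag{5.5}$$

For arbitrary $b\in B$, choose $w\in\Omega(b)$ and a reduced sequence $\mathbf i$ for $w$. Using the $\mathbf i$-data of $b$, define
$$\theta(b)=R_{i_1}(n_1)\cdots R_{i_h}(n_h)\,\theta_0(F_wb)\in\mathcal X(\Lambda).$$
By (L), this does not depend on $\mathbf i$. By (5.5) and the connectedness in Lemma 3.5, it does not depend on $w$. Choosing $w\ge s_i$ gives
$$\theta(b)=R_i(\varepsilon_i(b))\,\theta(F_ib)\qquad\text{for all }b\text{ and }i.\tag{5.6}$$
In particular, $\varepsilon_i^\Lambda(\theta b)\le\varepsilon_i(b)$ always holds.

Suppose $\theta$ preserves the weight of $b'=F_ib$. By seminormality,
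$$\varepsilon_i^\Lambda(\theta b')\ge-\langle\operatorname{wt}b',\alpha_i\rangle=\varepsilon_i(b').$$
So equality holds, and $\theta b'$ is the bottom of an $i$-string of the same length as that of $b'$. By (5.6), $\theta$ maps the $i$-string of $b$ isomorphically onto this string.

Induction on the length of a sequence taking $b$ into $\Sigma$ now shows that $\theta$ preserves all weights. The preceding paragraph then applies to every $b$ and $i$. Hence $\theta$ is a strict morphism of crystals.

Its target is connected by Lemma 5.2, so all its fibres have the same size. The fibre over the element of weight $l\lambda$ is a single point. Thus $\theta$ is an isomorphism, which proves part 1.

### 5.4. Perfectness and the limit

Write $\theta_\Lambda$ for this isomorphism. We have
$$\varepsilon(b)=\varepsilon(\theta_\Lambda b)+\Lambda.$$
By Lemma 5.1, $\varepsilon(b)$ has level at least $l$. By the same lemma, exactly one element has $\varepsilon(b)=\Lambda$, namely $b_\Lambda=\theta_\Lambda^{-1}(0)$. It satisfies $\varphi(b_\Lambda)=\tau\Lambda$.

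This holds for every dominant $\Lambda$ of level $l$. So $\varepsilon$ and $\varphi$ are bijections from the minimal elements of $B$ to the dominant weights of level $l$. The remaining axioms of a perfect crystal [KMN1] are that $B$ comes from a module, has a unique top weight element, and has connected tensor square. These were established in §3. This proves part 2.

Let $T_\Lambda$ be the one-element crystal of weight $\Lambda$. By (5.4), $\theta_\Lambda$ is an embedding
$$T_{\varepsilon(b_\Lambda)}\otimes B^{k,lc_k}\otimes T_{-\varphi(b_\Lambda)}\hookrightarrow\mathcal X.$$
It sends $b_\Lambda$ to $0$, where $\operatorname{wt}$, $\varepsilon$ and $\varphi$ all vanish. The images $\mathcal X(\Lambda)$ cover $\mathcal X$, since any given point satisfies $\chi_i\le\Lambda_i$ for large $\Lambda$. These are exactly the conditions defining a coherent family and its limit [KKM]. This proves part 3 and completes the proof of Theorem B. ∎
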